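\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}

\title{Finding Small Sparse Cuts Beyond the Random Walk Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that an undirected graph has a set of volume at most $k$ and conductance $\phi$.
Random walks find a set of volume $k^{1+\epsilon}$ and conductance $O(\sqrt{\phi/\epsilon})$, a guarantee that is empty once $\epsilon \le \phi$.
We show that this tradeoff is a limitation of random walks and not of the problem.
\begin{itemize}
\item For every fixed $\epsilon>0$, a polynomial time algorithm finds a set of volume $k^{1+\epsilon}$ and conductance at most $60\sqrt{\phi}$. The constant does not depend on $\epsilon$.
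\item There are weighted graphs in which every level set of volume at most $k^{1+\epsilon}$, of every random walk, pagerank or heat kernel vector, has conductance $\Omega(\sqrt{\phi/\epsilon})$.
\end{itemize}
The algorithm is deterministic and can be run locally, in time polynomial in $k$.
It shows that small set expansion is easy whenever the gap in volume is polynomial.
The small set expansion conjecture, where this gap is a constant, remains open.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an undirected graph with $n$ vertices and $m$ edges, and let $d(v)$ be the degree of $v$.
A set $S \subseteq V$ has volume $\vol(S)=\sum_{v\in S}d(v)$ and conductance $\phi(S)=|\delta(S)|/\vol(S)$, where $\delta(S)$ consists of the edges leaving $S$.
For $k \le m$, the small sparsest cut problem asks for $\phi_k(G)=\min_{\vol(S)\le k}\phi(S)$.
When $k=m$, Cheeger's inequality~\cite{alon-milman} gives a set of conductance $O(\sqrt{\phi_k(G)})$.
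A basic question is whether the same guarantee is possible for all $k$ without much loss in volume.

The small set expansion conjecture of Raghavendra and Steurer~\cite{rs} predicts that this is NP-hard if only a constant factor in volume may be lost.
In that regime, semidefinite programming gives conductance $O(\sqrt{\phi_k(G)\log(m/k)})$~\cite{rst} or $O(\phi_k(G)\sqrt{\log n\log(m/k)})$~\cite{bansal}.
The conjecture implies the unique games conjecture, a proof of which was recently announced~\cite{ugc}, but the converse implication is not known.

Bounds independent of $n$ have come from the random walk methods of local graph partitioning~\cite{st}.
Kwok and Lau~\cite{kl}, and independently Oveis Gharan and Trevisan~\cite{ogt}, obtained volume $k^{1+\epsilon}$ and conductance $O(\sqrt{\phi_k(G)/\epsilon})$.
The same factor $1/\epsilon$ appears in the work of Arora, Barak and Steurer~\cite{abs}.
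Kwok and Lau asked whether their analysis is tight.
Chan, Kwok and Lau~\cite{ckl} later showed that random walks cannot achieve a constant loss in volume.

A different approach, due to Barak et al.~\cite{bbhksz}, looks for a function of large $4$-norm in the span of the low eigenvectors of the Laplacian.
If this span has dimension $r$, the recent algorithm of Hopkins and Tiegel~\cite{ht} loses a factor of about $r^{1/8}$ in the norm, and so a factor of about $\sqrt r$ in volume.

\subsection{Main Results}

Our main result removes $\epsilon$ from the conductance guarantee.
Graphs are simple and connected, except in Theorem~\ref{thm:tight}.
Running times count exact arithmetic operations and eigendecompositions.

\begin{theorem}\label{thm:main}
For every fixed $\epsilon\in(0,1]$, there are deterministic polynomial time algorithms that, given $G$ and $k$, return
\begin{enumerate}
\item a set $S$ with $\phi(S)\le 7\sqrt{\phi_k(G)}$ and $\vol(S)=O_\epsilon(kn^{\epsilon})$;
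\item a set $S$ with $\phi(S)\le 60\sqrt{\phi_k(G)}$ and $\vol(S)\le k^{1+\epsilon}$.
\end{enumerate}
\end{theorem}

So the Cheeger guarantee is available at every scale, with an arbitrarily small polynomial loss in volume.
In particular $\epsilon$ may be much smaller than $\phi_k(G)$.
The second algorithm does not need to read the whole graph.

\begin{theorem}\label{thm:local}
Fix $\epsilon\in(0,1]$, and let $U\subseteq V$ satisfy $\vol(U)\le k\le m$ and $\phi(U)\le\phi$.
There is a subset $U'\subseteq U$ with $\vol(U')\ge\frac34\vol(U)$ such that, given $k$, $\phi$ and any vertex of $U'$, a deterministic algorithm finds a set $S$ with $\phi(S)\le60\sqrt\phi$ and $\vol(S)\le k^{1+\epsilon}$ in time $k^{O_\epsilon(1)}$.
\end{theorem}

The exponent in these running times is doubly exponential in $\epsilon^{-1}\log(2/\epsilon)$, so the algorithm is much slower than a random walk.
The next result shows that a random walk cannot do the same job, and it answers the question of Kwok and Lau.
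Let $P$ be the transition matrix of the walk.
A \emph{diffusion} from $v$ is a vector $p=\sum_{t\ge0}a_t\chi_vP^t$ with $a_t\ge0$, $\sum_ta_t=1$ and $a_0<1$.
Lazy random walks, pagerank and heat kernels are examples.
A \emph{level set} of $p$ is a prefix of an ordering of the vertices by decreasing $p(u)/d(u)$.

\begin{theorem}\label{thm:tight}
There is an absolute constant $c>0$ such that, whenever $0<\phi\le\frac12$ and $\phi\le\epsilon\le1$, the following holds for arbitrarily large $k$.
There is a weighted graph $G$ with $\phi_k(G)\le\phi$ in which every level set of volume at most $k^{1+\epsilon}$, of every diffusion from every vertex, has conductance at least $c\sqrt{\phi/\epsilon}$.
\end{theorem}

\subsection{Techniques}

As in~\cite{bbhksz}, we reduce the problem to maximizing a quartic form $\sum_v\langle w_v,x\rangle^4$ over the unit sphere.
We do not search for a good vector directly.
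We search for four subspaces on which a tensor power of the form has large Frobenius norm relative to their dimensions.
Such subspaces can be rounded to a vector, by the usual proof that hypercontractive norms are multiplicative (see~\cite{bbhksz}).

The subspaces are found by shrinking them in turn, using only spectral decompositions.
In the analysis we keep an unknown unit vector in each subspace, starting from the optimal solution.
At step $s$ out of $q$, the logarithm of the value of these vectors changes by at least $s/q$ times the change in the logarithm of the value of the subspaces, up to a small error.
At the last step the vectors are essentially no better than the subspaces.
Summation by parts then shows that the subspaces are, on average over the steps, almost as good as the optimal solution.
Letting the unknown optimum choose among a few branches of a search is familiar from the densest subgraph algorithm of Bhaskara et al.~\cite{bccfv}.

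For Theorem~\ref{thm:local}, the truncated random walk of~\cite{st,kl} is used only to reduce the graph to $\mathrm{poly}(k)$ vertices.
For Theorem~\ref{thm:tight}, we make the walk mix slowly inside the sparse set, and we hide what remains of the signal under a slower eigenfunction.

\section{Finding Small Sparse Cuts}\label{s:main}

Most of this section proves the following statement.
After fixing notation we describe the algorithm, and we prove an upper bound and a lower bound on the values of the subspaces that it constructs.
We return to graphs in Section~\ref{s:proof}.

\begin{theorem}\label{t:quartic}
For every $\epsilon\in(0,1]$ there are a number $r_0$ and a deterministic polynomial time algorithm that, given $w_1,\dots,w_n\in\mathbb R^r$ with $r\ge r_0$, finds a unit vector $x$ with
\[
\sum_v\langle w_v,x\rangle^4\ \ge\ r^{-\epsilon}\,\mathrm{opt},
\qquad\text{where}\quad
\mathrm{opt}=\max_{\|\xi\|=1}\sum_v\langle w_v,\xi\rangle^4 .
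\]
\end{theorem}

We assume $\mathrm{opt}>0$.
Set $q=\lceil10/\epsilon\rceil$ and $\tau=1/q^2$.
Choose $r_0\ge2$ such that
\begin{equation}\label{e:large}
2(\log_2N+2)\le N^\tau\qquad\text{for all }N\ge r_0 .
\end{equation}

\subsection{Tensors}

For a positive integer $a$, called the \emph{level}, put $N=r^a$.
For $\mathbf v\in[n]^a$ let $w_{\mathbf v}=w_{v_1}\otimes\dots\otimes w_{v_a}\in\mathbb R^N$, and let $T_a=\sum_{\mathbf v}w_{\mathbf v}^{\otimes4}$.
This is a symmetric $4$-linear form on $\mathbb R^N$.
We write $\Pi_X$ for the orthogonal projection onto a subspace $X$.

A \emph{box} is a quadruple $\mathbf X=(X_1,X_2,X_3,X_4)$ of nonzero subspaces of $\mathbb R^N$.
Its \emph{mass} $E(\mathbf X)$ is the squared Frobenius norm of the restriction of $T_a$ to $X_1\times\dots\times X_4$.
Its \emph{value} is
\[
F(\mathbf X)=E(\mathbf X)^{1/2}\prod_{i=1}^4(\dim X_i)^{-1/4}.
\]
Neither quantity depends on the order of the subspaces.
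Replacing each $X_i$ by $X_i\otimes X_i$ gives a box of level $2a$, whose dimensions, mass and value are the squares of the old ones.

The \emph{marginal} of the box on $X_1$ is $M=KK^T$, where $K$ is the restricted tensor written as a matrix with rows $X_1$ and columns $X_2\otimes X_3\otimes X_4$.
For every subspace $Y\subseteq X_1$ we have $E(Y,X_2,X_3,X_4)=\Tr(M\Pi_Y)$.

Let $M$ be any positive semidefinite operator on a subspace $X\subseteq\mathbb R^N$.
Group together the eigenvalues in $(2^{-i}\Tr M,\,2^{1-i}\Tr M]$ for each $1\le i\le\lceil\log_2N\rceil$, and put all remaining eigenvalues in one more group.
The eigenvectors of a nonempty group span a \emph{bucket} of $M$.
The buckets form an orthogonal decomposition of $X$.
By~\eqref{e:large} there are at most $N^\tau/2$ of them, and each bucket $Y$ satisfies
\begin{equation}\label{e:bucket}
\|M\Pi_Y\|\cdot\dim Y\le2\Tr M .
\end{equation}

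\begin{lemma}\label{l:cs}
Given a box $\mathbf X$, one can compute positive semidefinite operators $B_i$ on $X_i\otimes X_i$ with $\Tr B_i^2=E(\mathbf X)$ such that, for all $z_i\in X_i$,
\[
T_a(z_1,z_2,z_3,z_4)^4\le\prod_{i=1}^4\langle z_i\otimes z_i,\,B_i(z_i\otimes z_i)\rangle .
\]
\end{lemma}

\begin{proof}
For a matrix $K$ let $|K|=(K^TK)^{1/2}$.
Both $|K|$ and $|K^T|$ have the same Frobenius norm as $K$.
The singular value decomposition and Cauchy--Schwarz give $(x^TKy)^2\le(x^T|K^T|x)(y^T|K|y)$.

Apply this to the restricted tensor, with rows $X_1\otimes X_2$ and columns $X_3\otimes X_4$.
The square of $T_a(z_1,\dots,z_4)$ is then at most the product of one tensor evaluated at $(z_1,z_2,z_1,z_2)$ and another evaluated at $(z_3,z_4,z_3,z_4)$.
Write the first as a matrix with rows $X_1\otimes X_1$ and columns $X_2\otimes X_2$, and apply the inequality again to obtain $B_1$ and $B_2$.
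The second gives $B_3$ and $B_4$ in the same way.
\end{proof}

\subsection{Algorithm}

A \emph{chain} of length $j\le q$ is a sequence $X_{-3},X_{-2},\dots,X_j$ of nonzero subspaces of $\mathbb R^N$, with $X_s=\mathbb R^N$ for $s\le0$ and $X_s\subseteq X_{s-4}$ for $s\ge1$.
Its boxes are $\mathbf X_s=(X_{s-3},X_{s-2},X_{s-1},X_s)$ for $0\le s\le j$.
We start from the chain of length $0$ and level $1$, and allow three kinds of moves.

\begin{description}
\item[Extend] (if $j<q$). Choose a bucket $Y$ of the marginal of $\mathbf X_j$ on $X_{j-3}$. Append $X_{j+1}=Y$.
\item[Retract] (if $4\le j<q$). Choose a bucket $Y$ of the same marginal. Replace $X_{j-3}$ by $Y$, and delete all later subspaces.
\item[Square] (if $j=q$). Let $B_{q-3},\dots,B_q$ be the operators of Lemma~\ref{l:cs} for $\mathbf X_q$. Choose $s\in\{q-3,\dots,q\}$ and a bucket $Y$ of $B_s^2$. Replace every subspace of the chain by its tensor square, which doubles the level. Then replace the subspace of index $s$ by $Y$, and delete all later subspaces.
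\end{description}

The algorithm tries every sequence of at most $q^{2q}$ moves.
For each subspace $X$ of level $a$ that appears, it regards $\Pi_X$ as a $2a$-linear form on $\mathbb R^r$.
A \emph{slice} of a multilinear form is a vector obtained by fixing all arguments but one, each to some $w_v$ or to a standard basis vector.
The algorithm normalizes all nonzero slices of all these forms, and outputs one that maximizes $\sum_v\langle w_v,x\rangle^4$.
Let $\mu$ be this maximum.

The level never exceeds $a_{\max}=2^{q^{2q}}$, and each move has $O(a_{\max}\log r)$ choices.
So for fixed $\epsilon$ the running time is $(n+r)^{O(a_{\max})}$.
We will show that every box that appears has value at most $\mu^a$, and that some box has value at least $(r^{-\epsilon}\mathrm{opt})^a$.
Together these prove Theorem~\ref{t:quartic}.

\subsection{Upper Bound}

\begin{theorem}\label{t:ub}
Every box $\mathbf X$ of level $a$ constructed by the algorithm satisfies $F(\mathbf X)\le\mu^a$.
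\end{theorem}

\begin{proof}
Let $\Phi$ be a $b$-linear form on $\mathbb R^r$ each of whose slices $y$ satisfies $\sum_v\langle w_v,y\rangle^4\le\mu\|y\|^4$.
We claim that
\begin{equation}\label{e:mult}
\sum_{v_1,\dots,v_b}\Phi(w_{v_1},\dots,w_{v_b})^4\le\mu^b\|\Phi\|_F^4 .
\end{equation}
This is clear for $b=1$.
For $b>1$, let $y_c$ range over the slices in which the last $b-1$ arguments are standard basis vectors.
By induction applied to the forms $\Phi(w_v,\cdot)$, and then by Minkowski's inequality, the left side of~\eqref{e:mult} is at most
\[
\mu^{b-1}\sum_v\Big(\sum_c\langle w_v,y_c\rangle^2\Big)^2
\le\mu^{b-1}\Big(\sum_c\sqrt\mu\,\|y_c\|^2\Big)^2=\mu^b\|\Phi\|_F^4 .
\]
This proves the claim.
Since $\|\Pi_X\|_F^2=\dim X$, H\"older's inequality and~\eqref{e:mult} give
\[
E(\mathbf X)=\sum_{\mathbf u,\mathbf v}\prod_{i=1}^4\langle w_{\mathbf u},\Pi_{X_i}w_{\mathbf v}\rangle
\le\prod_{i=1}^4\big(\mu^{2a}(\dim X_i)^2\big)^{1/4}.
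\]
Taking square roots completes the proof.
\end{proof}

\subsection{Lower Bound}

We use an optimal vector $\xi$ to select one sequence of moves.

\begin{theorem}\label{t:lb}
The algorithm constructs a box $\mathbf X$, of some level $a$, with $F(\mathbf X)\ge(r^{-\epsilon}\mathrm{opt})^a$.
\end{theorem}

\begin{proof}
Attach unit vectors $z_s\in X_s$ to a chain as follows.
For $s\le0$ let $z_s=\xi^{\otimes a}$.
For $s\ge1$ let
\[
g_s=T_a(z_{s-3},z_{s-2},z_{s-1},\cdot)\in\mathbb R^N,
\qquad z_s=\Pi_{X_s}g_s/\|\Pi_{X_s}g_s\| .
\]
Our moves will keep these projections nonzero.
Define
\begin{align*}
h_s&=\log_N\dim X_s, & e_s&=\log_NE(\mathbf X_s),\\
y_s&=\log_NT_a(z_{s-3},\dots,z_s), & f_s&=\log_NF(\mathbf X_s).
\end{align*}
Then $y_0=\log_r\mathrm{opt}$, and $y_s=\log_N\|\Pi_{X_s}g_s\|$ for $s\ge1$.
As $e_s\ge2y_s$, all these numbers are finite.
Taking tensor squares of all subspaces replaces $z_s$ by $z_s\otimes z_s$ and $N$ by $N^2$, so it changes none of them.

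Put $\alpha_s=\max(s,0)/q$.
Call a nonzero subspace $Y\subseteq X_s$ \emph{heavy at $s$} if
\begin{equation}\label{e:heavy}
\|\Pi_Yz_s\|>N^{\tau}\Big(\frac{\dim Y}{\dim X_s}\Big)^{\alpha_s/4}.
\end{equation}
The left side is at most $1$.
So nothing is heavy at $s\le0$, and a heavy subspace has $\log_N\dim Y<h_s-4\tau$.

\medskip\noindent\emph{The invariant.}
Let $M_s$ be the marginal of $\mathbf X_{s-1}$ on $X_{s-4}$.
For each index $s\ge1$ of the current chain we maintain a number $\ell_s\in[h_s,h_{s-4}]$ such that
\begin{align}
\|\Pi_{X_s}M_s\Pi_{X_s}\|&\le N^{e_{s-1}-\ell_s+\tau},\label{e:inv1}\\
y_s-y_{s-1}&\ge\frac{\alpha_{s-4}}4(h_{s-4}-\ell_s)+\frac{\alpha_s}4(h_s-\ell_s)-2\tau.\label{e:inv2}
\end{align}
Both conditions survive taking tensor squares.
They also survive, with the same $\ell_s$, if we replace $X_s$ by a heavy subspace $Y$ and delete the later subspaces.
Indeed, the left side of~\eqref{e:inv1} cannot increase.
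In~\eqref{e:inv2}, the number $y_s$ changes by $\log_N\|\Pi_Yz_s\|$, which by~\eqref{e:heavy} exceeds $\alpha_s/4$ times the change in $h_s$.

\medskip\noindent\emph{The moves.}
Suppose that the length is $j<q$, and put $s=j+1$.
If some bucket of $M_s$ is heavy at $s-4$, we Retract to it.
Otherwise we use
\[
N^{y_{s-1}}=\langle g_s,z_{s-4}\rangle=\sum_Y\langle\Pi_Yg_s,\Pi_Yz_{s-4}\rangle,
\]
where $Y$ ranges over the buckets of $M_s$.
Some bucket has $\|\Pi_Yg_s\|\,\|\Pi_Yz_{s-4}\|\ge N^{y_{s-1}-\tau}$.
We Extend by this bucket and set $\ell_s=h_s=\log_N\dim Y$.
As $Y$ is not heavy at $s-4$,
\[
y_s\ge y_{s-1}-2\tau+\frac{\alpha_{s-4}}4(h_{s-4}-\ell_s),
\]
which is~\eqref{e:inv2}.
Condition~\eqref{e:inv1} follows from~\eqref{e:bucket}, since $\Tr M_s=N^{e_{s-1}}$.

Suppose now that the length is $q$.
If, for some $s\ge q-3$, a bucket of $B_s^2$ is heavy at $s$ in the squared chain, we make that Square move.
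Otherwise we stop.

\medskip\noindent\emph{Termination.}
Let $c_s$ count the replacements of $X_s$ by a heavy subspace since the index $s$ was last appended.
Each of them lowers $h_s\in[0,1]$ by more than $4\tau$, so $c_s\le q^2/4$.
Every move increases the word $(c_1,\dots,c_j)$ in dictionary order.
There are at most $(q^2/4+2)^q\le q^{2q}$ such words.
So we stop, at a chain of length $q$ that the algorithm constructs.
The rest of the proof concerns this chain.

\medskip\noindent\emph{The last box.}
Let $q-3\le s\le q$, and let $Y$ be a bucket of $B_s^2$.
By~\eqref{e:bucket} and the stopping rule,
\[
\|B_s\Pi_Y\|\le\Big(\frac{2N^{e_q}}{\dim Y}\Big)^{1/2},
\qquad
\|\Pi_Y(z_s\otimes z_s)\|^2\le N^{4\tau}\Big(\frac{\dim Y}{N^{2h_s}}\Big)^{\alpha_s/2}.
\]
Multiply these bounds, use $\alpha_s\le1$, and sum over the at most $N^{2\tau}/2$ buckets.
This gives
\[
\langle z_s\otimes z_s,B_s(z_s\otimes z_s)\rangle\le N^{e_q/2-\alpha_sh_s+6\tau}.
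\]
By Lemma~\ref{l:cs},
\begin{equation}\label{e:last}
y_q\le\frac{e_q}2-\frac14\sum_{s=q-3}^q\alpha_sh_s+6\tau\le f_q+\frac3{2q}+6\tau .
\end{equation}

\medskip\noindent\emph{Summation by parts.}
Since $E(\mathbf X_s)=\Tr(M_s\Pi_{X_s})$, condition~\eqref{e:inv1} gives $e_s\le e_{s-1}+h_s-\ell_s+\tau$.
Hence
\[
f_s-f_{s-1}=\frac{e_s-e_{s-1}}2+\frac{h_{s-4}-h_s}4\le\frac{h_{s-4}+h_s-2\ell_s}4+\frac\tau2 .
\]
Compare this with~\eqref{e:inv2}.
Using $0\le\alpha_s-\alpha_{s-4}\le4/q$ and $0\le h_{s-4}-\ell_s\le h_{s-4}-h_s$, we obtain
\[
y_s-y_{s-1}\ge\alpha_s(f_s-f_{s-1})-\frac{h_{s-4}-h_s}q-3\tau .
\]
Sum over $1\le s\le q$.
The differences $h_{s-4}-h_s$ add up to at most $4$, and so
\[
y_q-y_0\ge f_q-\frac1q\sum_{s=0}^{q-1}f_s-\frac4q-3q\tau .
\]
Together with~\eqref{e:last}, $\tau=1/q^2$ and $q\ge10$, this yields
\[
\frac1q\sum_{s=0}^{q-1}f_s\ge y_0-\frac{10}q\ge\log_r\mathrm{opt}-\epsilon .
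\]
So one of the boxes $\mathbf X_s$ has the required value.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{s:proof}

For functions on $V$ we use the inner product $\langle f,g\rangle=\sum_vd(v)f(v)g(v)$ and the norms $\|f\|_p^p=\sum_vd(v)|f(v)|^p$.
The Rayleigh quotient of $f$ is $\mathcal R(f)=\sum_{uv\in E}(f(u)-f(v))^2/\|f\|_2^2$.
The next lemma is a constructive form of the connection in~\cite{bbhksz}.

\begin{lemma}\label{l:round}
Let $R\subseteq V$, $\lambda>0$ and $r\ge\max(|R|,r_0)$ be given.
Suppose that some nonzero $f$ with $\mathcal R(f)\le\lambda$ is supported on a subset of $R$ of volume at most $k$.
Then, in time polynomial in $r$ and $\vol(R)$, we can find $S\subseteq R$ with $\phi(S)\le7\sqrt\lambda$ and $\vol(S)\le8kr^\epsilon$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the self-adjoint operator on the functions supported in $R$ that satisfies
\[
\langle g',\Delta g\rangle=\sum_{uv\in E}(g(u)-g(v))(g'(u)-g'(v)).
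\]
Let $\psi_1,\psi_2,\dots$ be an orthonormal basis of the span $Z$ of its eigenfunctions with eigenvalue at most $2\lambda$.
Write $\rho(g)=\|g\|_4^4/\|g\|_2^4$, and note that $1/\vol(R)\le\rho(g)\le1$.

Normalize $\|f\|_2=1$, and let $\bar f$ be the projection of $f$ onto $Z$.
Then $\|\bar f\|_2^2\ge1/2$.
By H\"older's inequality on the support of $f$, we have $\|\bar f\|_2^2=\langle\bar f,f\rangle\le k^{1/4}\|\bar f\|_4$.
So $\rho(\bar f)\ge1/(4k)$.
Apply Theorem~\ref{t:quartic} to the vectors $w_v=d(v)^{1/4}(\psi_1(v),\psi_2(v),\dots)$ for $v\in R$, padded with zeros to dimension $r$.
It returns $g\in Z$ with $\rho(g)\ge1/(4kr^\epsilon)$.

As long as $\|\Delta g\|_4>4\lambda\|g\|_4$, replace $g$ by $\Delta g\in Z$.
Since $\|\Delta g\|_2\le2\lambda\|g\|_2$, each replacement multiplies $\rho(g)$ by at least $16$, so there are $O(\log\vol(R))$ of them.
Now normalize $\|g\|_2=1$ and put $\rho=\rho(g)$.
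Then $\langle g^3,\Delta g\rangle\le\|g\|_4^3\|\Delta g\|_4\le4\lambda\rho$.
By Cauchy--Schwarz and the Stroock--Varopoulos inequality $(x^2-y^2)^2\le\frac43(x-y)(x^3-y^3)$,
\[
\sum_{uv\in E}|g(u)^4-g(v)^4|
\le\Big(\frac43\langle g^3,\Delta g\rangle\Big)^{1/2}\Big(\sum_{uv\in E}(g(u)^2+g(v)^2)^2\Big)^{1/2}
\le\rho\sqrt{32\lambda/3}.
\]
Let $h=\max(g^4-\rho^2/4,0)$.
Its support has volume at most $2/\rho\le8kr^\epsilon$.
Since $\min(g^4,\rho^2/4)\le\rho g^2/2$, we have $\|h\|_1\ge\rho/2$.
By the coarea formula, one of the nonempty sets $\{h>\theta\}$ with $\theta\ge0$ has conductance at most
\[
\sum_{uv\in E}|h(u)-h(v)|\Big/\|h\|_1\le2\sqrt{32\lambda/3}\le7\sqrt\lambda.\qedhere
\]
\end{proof}

The indicator of a set $U$ has Rayleigh quotient $\phi(U)$, and $\phi_k(G)$ is one of $O(k^2)$ fractions.
For Theorem~\ref{thm:main}(1), run Lemma~\ref{l:round} with $R=V$, $r=\max(n,r_0)$ and each of these fractions as $\lambda$.
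Return the sparsest output that obeys the volume bound.
Theorem~\ref{thm:main}(2) follows in the same way from Theorem~\ref{thm:local}, by also trying every initial vertex.

\section{Local Graph Partitioning}\label{s:local}

It remains to find, starting from a single vertex, a region $R$ of volume $\mathrm{poly}(k)$ to which Lemma~\ref{l:round} applies.
The region need not contain $U$.
It only has to support a function on $U$ with small Rayleigh quotient.
We first identify the good initial vertices and then construct the region.

We may assume $\phi\le1/16$, since otherwise the initial vertex alone is a valid output.
Also $\phi\ge1/k$, as $G$ is connected.

\subsection{Good Initial Vertices}

Let $D$ be the degree matrix, $\mathcal L$ the normalized Laplacian, and $\mathcal L_U$ its principal submatrix on $U$.
Let $Q$ be the projection onto the eigenvectors of $\mathcal L_U$ with eigenvalue at most $16\phi$.
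Define $U'=\{v\in U:Q(v,v)\ge1/(16k)\}$.
The following lemma plays the role of the bound on good initial vertices in~\cite{ogt}.

\begin{lemma}\label{l:good}
$\vol(U')\ge\frac34\vol(U)$.
\end{lemma}

\begin{proof}
The Euclidean unit vector $x=D^{1/2}\chi_U/\sqrt{\vol(U)}$ satisfies $x^T\mathcal L_Ux\le\phi$, so $\|x-Qx\|\le1/4$.
Since $(Qx)(v)^2\le Q(v,v)$ and $|U|\le k$, the restriction of $Qx$ to $U-U'$ has norm at most $1/4$.
So the restriction of $x$ to $U-U'$ has squared norm at most $1/4$.
\end{proof}

\subsection{Computing the Region}

\begin{lemma}\label{l:region}
Given $v\in U'$, we can compute in time $k^{O(1)}$ a set $R$ with $\vol(R)\le(16k)^{19}$ such that some nonzero function supported in $R\cap U$ has Rayleigh quotient at most $68\phi$.
\end{lemma}

\begin{proof}
Let $t=\lceil\ln(16k)/\phi\rceil$ and $M=I-\mathcal L_U/2$.
Put $m_j=M^j(v,v)$, and let $f=D^{-1/2}M^t\chi_v$, extended by zero outside $U$.
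Then $\|f\|_2^2=m_{2t}$ and $1-\mathcal R(f)/2=m_{2t+1}/m_{2t}$.
As $v\in U'$,
\[
m_{2t}\ge\frac{(1-8\phi)^{2t}}{16k}\ge\frac{e^{-32\phi t}}{16k}\ge(16k)^{-34}.
\]
The $m_j$ are the moments of a probability measure on $[0,1]$.
Therefore
\[
m_{2t+1}/m_{2t}\ge m_{2t}^{1/(2t)}\ge(1-8\phi)e^{-\phi/2},
\]
and so $\mathcal R(f)\le17\phi$.

Let $\theta=(16k)^{-18}$ and $f'=\max(f-\theta,0)$.
Since $f\ge0$, we have $\|f-f'\|_2\le\theta\sqrt k\le\|f\|_2/2$.
Truncation does not increase differences along edges, so $\mathcal R(f')\le68\phi$.

Let $p_t$ be the distribution of the lazy random walk from $v$ after $t$ steps, and let $\beta=(16k)^{-19}$.
The matrix $M$ is a principal submatrix of the nonnegative matrix $I-\mathcal L/2$, which gives $f(u)\le\sqrt{d(v)}\,p_t(u)/d(u)$.
Hence $p_t(u)\ge2\beta d(u)$ on the support of $f'$.

For any threshold $\eta>0$, the truncated random walk computes in time $O(t/\eta)$ a nonnegative vector $\tilde p_t$ with $\tilde p_t\le p_t\le\tilde p_t+\eta td$ (see~\cite[Lemma~3.1]{kl}).
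Take $\eta=\beta/t$ and $R=\{u:\tilde p_t(u)\ge\beta d(u)\}$.
Then $R$ contains the support of $f'$, and $\vol(R)\le1/\beta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

Compute $R$ by Lemma~\ref{l:region}.
Apply Lemma~\ref{l:round} with $\lambda=68\phi$, $r=(16k)^{19}$, and $\epsilon/40$ in place of $\epsilon$.
If $k$ exceeds a constant depending on $\epsilon$, then $r\ge r_0$ and the output satisfies
\[
\phi(S)\le7\sqrt{68\phi}\le60\sqrt\phi,
\qquad
\vol(S)\le8k(16k)^{19\epsilon/40}\le k^{1+\epsilon}.
\]
For smaller $k$ we try all subsets of $R$.
By Cheeger's inequality, the support of $f'$ contains a set of conductance at most $\sqrt{136\phi}$, and this set has volume at most $k$.

\section{A Tight Example for Random Walk}

We prove Theorem~\ref{thm:tight}.
We first construct a graph $H$ on which the walk spreads slowly, and then hide copies of $H$ in a larger graph.
Throughout, $\phi$ and $\epsilon$ are fixed and $h$ is sufficiently large.

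\subsection{A Slowly Mixing Piece}

Let $H_0$ be a cubic graph on $h$ vertices in which every set $X_0$ of at most $h/2$ vertices has at least $c_0|X_0|$ boundary edges, for an absolute constant $c_0>0$.
Form $H$ by replacing each edge with a path of $\ell=\lceil12\sqrt{\epsilon/\phi}\rceil$ edges.
Then $\vol(H)=3\ell h$.
Let $P_H$ be the random walk on $H$, and let $\pi$ be its stationary distribution.

\begin{lemma}\label{l:piece}
The graph $H$ has the following properties.
\begin{enumerate}
\item Every set $X$ with $\pi(X)\le1/4$ has conductance $\Omega(1/\ell)$.
\item For every vertex $v$ there is a set $B$ with $\pi(B)\le1/8$ such that, for all $t$,
\[
\sum_{u\notin B}P_H^t(v,u)\le(1+\phi/4)^t(128/h)^{5\epsilon}.
\]
The set $B$ contains $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ have $b$ boundary edges, and let $X_0$ be the set of vertices of $H_0$ in $X$.
Each path that meets $X$ either lies in $X$ or contains a boundary edge.
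If $|X_0|\le h/2$, then $b\ge c_0|X_0|$ and at most $3|X_0|/2$ paths lie in $X$.
Otherwise at least half of the paths meet $X$, while at most a quarter lie in $X$, so $b\ge3h/8$.
In both cases $\vol(X)=O(\ell b)$.

For the second part, a \emph{crossing} is a portion of the walk from a vertex of $H_0$ to its first visit to a different vertex of $H_0$.
The durations of the crossings are independent.
Each is distributed as the time $\sigma$ that a simple random walk on $\mathbb Z$ takes to go from $0$ to $\pm\ell$.
If $\cosh\omega=1+\phi/4$, then optional stopping gives
\[
\mathbb E\,(1+\phi/4)^{-\sigma}=\frac1{\cosh(\ell\omega)}\le\frac1{1+\ell^2\phi/4}\le\frac1{1+31\epsilon}\le2^{-5\epsilon}.
\]
Let $J=\lfloor\log_2h\rfloor-6$.
By Markov's inequality, the walk completes $J$ crossings by time $t$ with probability at most $(1+\phi/4)^t2^{-5\epsilon J}$.
Let $B$ be the set of vertices that can be reached from $v$ with fewer than $J$ crossings.
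It is covered by $6\cdot2^J$ paths, each of volume at most $3\ell$, so $\pi(B)\le1/8$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tight}}

Let $K=\lceil h^{2\epsilon}\rceil$ and $L=\lceil7/\sqrt\phi\rceil$.
The vertices of $G$ are the triples $(i,u,j)\in[K]\times V(H)\times\mathbb Z_L$.
One step of the walk makes two independent updates.
\begin{itemize}
\item With probability $1-\phi$, the index $i$ is kept and $u$ takes a step of $P_H$. With probability $\phi$, the index $i$ is resampled uniformly and $u$ is resampled from $\pi$.
\item The coordinate $j$ stays with probability $1/2$, and moves to each of $j\pm1$ with probability $1/4$.
\end{itemize}
This chain is reversible.
It is the random walk on a weighted graph, with loops, in which $(i,u,j)$ has the same degree as $u$ in $H$.
The set $\{1\}\times V(H)\times\mathbb Z_L$ has volume $k=3\ell hL$ and conductance at most $\phi$.
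Call the vertices with a given $j$ a \emph{layer}.
A layer has volume $3\ell hK>k^{1+\epsilon}$.

Consider a diffusion $p$ with coefficients $a_t$.
By symmetry it starts at $(1,v,0)$.
Let $c_t$ be the distribution of the third coordinate at time $t$.
The vertices are ordered by the score $Kp(i,u,j)/\pi(u)=b(j)+\mathbf 1_{i=1}\,e(u,j)$, where
\begin{align*}
b(j)&=\sum_ta_t\big(1-(1-\phi)^t\big)c_t(j),\\
e(u,j)&=K\sum_ta_t(1-\phi)^tc_t(j)\,P_H^t(v,u)/\pi(u).
\end{align*}
Let $A=\sum_{t\ge1}a_t(1-\phi/4)^t$, which is positive.

The lazy walk on $\mathbb Z_L$ has nonnegative eigenvalues, and its second eigenvalue is at least $1-10/L^2\ge1-\phi/4$.
Every term in the Fourier expansion of $c_t(0)-c_t(j)$ is nonnegative.
Keeping only the first harmonic gives $c_t(0)-c_t(j)\ge\gamma(1-\phi/4)^t$ for $j\ne0$, where $\gamma>0$ depends only on $L$.
Hence
\begin{equation}\label{e:gap}
b(0)-b(j)\ge\phi\gamma A\qquad\text{for }j\ne0 .
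\end{equation}
On the other hand, Lemma~\ref{l:piece}(2) gives
\begin{equation}\label{e:far}
\sum_{u\notin B}\pi(u)e(u,j)\le K(128/h)^{5\epsilon}A\le\phi\gamma A/8 .
\end{equation}

Let $S$ be a level set of volume at most $k^{1+\epsilon}$, and let $S_j$ be its part in layer $j$.
As $S$ cannot contain all of layer $0$, every vertex of $S$ has score at least $b(0)$.
Let $j\ne0$.
By~\eqref{e:gap}, every vertex of $S_j$ has $i=1$ and $e(u,j)\ge\phi\gamma A$.
By~\eqref{e:far} and Markov's inequality, $S_j$ is a subset of one copy of $H$ with $\pi$-measure at most $1/4$.
A step keeps $i$ and $j$ and follows $P_H$ with probability $(1-\phi)/2\ge1/4$.
So by Lemma~\ref{l:piece}(1), edges of total weight $\Omega(\vol(S_j)/\ell)$ leave $S$ inside layer $j$.

If $\vol(S_0)\le\frac23\vol(S)$, summing over $j\ne0$ gives $\phi(S)=\Omega(1/\ell)$.
Otherwise, the edges from $S_0$ to the part of layer $1$ outside $S$ have weight at least $(\vol(S_0)-\vol(S_1))/4\ge\vol(S)/12$.
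In both cases $\phi(S)=\Omega(\sqrt{\phi/\epsilon})$, which proves Theorem~\ref{thm:tight}.

\section{Concluding Remarks}

By Theorem~\ref{thm:main}(1), for every fixed $\epsilon>0$ one can distinguish $\phi_k(G)\le1/200$ from $\phi_{kn^\epsilon}(G)>1/2$ in polynomial time.
So, unless P$=$NP, no reduction can prove the small set expansion conjecture with a polynomial gap in volume, however small the exponent.
The random walk algorithms rule this out only for exponents larger than a constant times the conductance.

This falls short of deciding the conjecture.
As Kwok and Lau observed~\cite{kl}, the same conductance guarantee with volume $O(k)$ would disprove it.
A chain of length $q$ loses a factor $r^{O(1/q)}$, so a constant loss would require $q=\Omega(\log r)$, which is far beyond the reach of our running time.
It also remains open whether Theorem~\ref{thm:local} holds with a running time almost linear in $k$.

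\end{document}
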